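\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\one}{\mathbf 1}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\term}[1]{\textbf{\textit{#1}}}

\begin{document}

\title[$L_p$ is not prime for $0<p<1$]{Unbounded topologies and complemented subspaces: $L_p$ is not prime for $0<p<1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quasi-Banach space, prime space, complemented subspace, unbounded topology, rearrangement invariant space.}
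\subjclass[2020]{Primary: 46A16. Secondary: 46A40, 46E30}

\begin{abstract}
Let $0<p<1$. Kalton asked whether $L_p[0,1]$ is prime, that is, isomorphic to each of its infinite-dimensional complemented subspaces. We show that it is not, and that the same is true of every rearrangement invariant quasi-Banach space on $[0,1]$ with upper Boyd index less than one. Such a space has trivial dual, so we use convergence in measure in place of the weak topology. This gives every operator a bounded diagonal, and hence gives the algebra of operators a non-zero continuous functional. We then construct an explicit projection onto a space whose algebra of operators has no such functional. Together with Kalton's work, this shows that $L_p$ has exactly two non-zero complemented subspaces up to isomorphism.
\end{abstract}

\maketitle

\section{Preliminaries}

Scalars are real, $\mu$ is Lebesgue measure on $[0,1]$, and $L_p=L_p(\mu)$ for $0\le p\le\infty$. We write $\LL(X)$ for the algebra of bounded operators on a quasi-Banach space $X$, with the operator quasi-norm. A space has \term{trivial dual} if its only continuous linear functional is zero. An infinite-dimensional space is \term{prime} if it is isomorphic to each of its infinite-dimensional complemented subspaces.

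For $1\le p<\infty$ the space $L_p$ is not prime, since it contains a complemented copy of $\ell_p$. For $0<p<1$ this example is unavailable, because $L_p$ has trivial dual. In that range Stiles \cite{St} proved that $\ell_p$ is prime. Kalton \cite{K78} described the operators on $L_p$ and showed that, in any decomposition of $L_p$ into two summands, one summand is isomorphic to $L_p$. He left open whether $L_p$ is prime; see also \cite{K81,KPR,K03}. We know of no earlier solution for any $0<p<1$.

Let $\tau$ be a locally solid topology on a vector lattice. In the \term{unbounded topology} $u\tau$, a net $(x_\alpha)$ is null when all of its truncations $|x_\alpha|\wedge u$, $u\ge0$, are $\tau$-null. Taylor \cite[Sections 5 and 6]{Tay} showed, with no assumption of local convexity, that all Hausdorff Lebesgue topologies on a vector lattice have the same unbounded topology. This topology is minimal, and its completion is the universal completion of the lattice. For an order dense ideal of $L_0$ it is the topology of convergence in measure, given by the monotone subadditive functional
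\[
\rho(x)=\int |x|\wedge\one\,d\mu .
\]
The universal completion is then $L_0$, and $uo$-convergence of sequences is convergence almost everywhere. In Section~\ref{s:diag} we estimate truncations instead of quasi-norms, and look for limits in $L_0$.

For $x\in L_0$ and $t>0$ put $m_x(t)=\mu(|x|>t)$.

\begin{defn}
An \term{r.i.\ space} is a non-zero linear subspace $X$ of $L_0$ with a complete quasi-norm such that $x\in X$, $y\in L_0$ and $m_y\le m_x$ imply $y\in X$ and $\|y\|\le\|x\|$.
\end{defn}

Fix $\kappa\ge1$ with $\|x+y\|\le\kappa(\|x\|+\|y\|)$, and set
\[
H(s)=\sup\{\|y\| : \|x\|\le1,\ m_y\le s\,m_x\},\qquad s>0.
\]
If $x\in X$ and $m_y\le 2^nm_x$, then $y$ is equidistributed with a sum of $2^n$ disjoint functions whose distribution functions are at most $m_x$. Hence $y\in X$, and
\begin{equation}\label{dilation}
H(2^n)\le(2\kappa)^n\quad(n\ge0),\qquad H(s)\le1\quad(s\le1).
\end{equation}
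In particular $L_\infty\subseteq X$. We normalize so that $\|\one\|=1$ and put $\varphi(s)=\|\one_{[0,s]}\|$. Then $\varphi(s)\le H(s)$ and $\varphi(s)\le2\kappa\varphi(s/2)$ for $0<s\le1$.

\begin{defn}
An r.i.\ space $X$ has \term{upper Boyd index less than one}, written $q_X<1$, if there are $0<q<1$ and $C$ such that $H(s)\le Cs^{1/q}$ for $0<s\le1$.
\end{defn}

For $L_p$ and the Lorentz spaces $L_{p,r}$, $0<r\le\infty$, one has $H(s)\le s^{1/p}$. These spaces therefore qualify when $0<p<1$. Our main result is the following.

\begin{theorem}\label{main}
Let $X$ be an r.i.\ space with $q_X<1$. Then $X$ has an infinite-dimensional complemented subspace $Z$ such that no complemented subspace of $Z$ is isomorphic to $X$. In particular, $L_p$ is not prime for any $0<p<1$.
\end{theorem}

Section~\ref{s:diag} shows that $\LL(X)$ has a non-zero continuous functional. Sections~\ref{s:kernel} and~\ref{s:proj} construct $Z$ and show that $\LL(Z)$ has none. Section~\ref{s:Lp} lists the complemented subspaces of $L_p$. The letter $C$ denotes constants that may change from line to line.

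\section{Unbounded convergence and the diagonal of an operator}\label{s:diag}

We begin by comparing the two topologies on an r.i.\ space.

\begin{lemma}\label{compare}
Let $X$ be an r.i.\ space.
\begin{enumerate}
\item There are $0<a<1$ and $C$ such that $\rho(x)\le C\|x\|^a$ for all $x\in X$.
\item If $A=\sum_{n\ge1}\kappa^n\|x_n\|<\infty$, then $\sum|x_n|$ converges a.e.\ to an element of $X$ of quasi-norm at most $\kappa A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose $0<a<1$ with $2^{1/a}\ge2\kappa$. Then $\varphi(2^{-n})\ge2^{-n/a}$, so $\varphi(s)\ge(s/2)^{1/a}$ on $[0,1]$. Since $t\varphi(m_x(t))\le\|x\|$, we get $m_x(t)\le2(\|x\|/t)^a$. Now use $\rho(x)=\int_0^1m_x(t)\,dt$.

(ii) By the quasi-triangle inequality, the partial sums are Cauchy in $X$ and have quasi-norm at most $A$. Their limit has quasi-norm at most $\kappa A$. By (i) it is also their limit in measure, and hence a.e., since they increase.
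\end{proof}

Let $\pi_n$ be the partition of $[0,1]$ into dyadic intervals of length $2^{-n}$. For $T\in\LL(X)$ define the functions
\[
d_n(T)=\sum_{E\in\pi_n}\one_E\cdot T\one_E,\qquad
v_n(T)=\sum_{E\in\pi_n}|T\one_E|.
\]
The sequence $(v_n(T))$ is increasing. In a reflexive space one could take a weak cluster point of $(d_n(T))$. Here we will obtain a $uo$-limit in $L_0$.

We use the following fact twice. If $\varepsilon_i$ are finitely many independent symmetric signs and $c_i$ are scalars, then
\begin{equation}\label{signs}
\mathbb P\Bigl(\Bigl|\sum_i\varepsilon_ic_i\Bigr|\ge\max_i|c_i|\Bigr)\ge\tfrac12 .
\end{equation}
To see this, condition on all signs except that of a largest coefficient.

\begin{lemma}\label{variation}
If $q_X<1$ and $T\in\LL(X)$, then $(v_n(T))$ is order bounded in $L_0$.
\end{lemma}

\begin{proof}
Fix $n$. For $0\le j\le n$, let $y_j(s)$ be the $2^j$-th largest of the numbers $|T\one_E(s)|$, $E\in\pi_n$. Then $v_n(T)\le\sum_{j=0}^n2^jy_j$.

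Fix $j$. Choose $\Lambda\subseteq\pi_n$ uniformly at random among the subsets of size $2^{n-j}$, choose independent signs, and put $x=\sum_{E\in\Lambda}\varepsilon_E\one_E$. Always $\|x\|=\varphi(2^{-j})$. The probability that $\Lambda$ misses a given family of $2^j$ intervals is at most $(1-2^{-j})^{2^j}\le\frac12$. By \eqref{signs}, for almost every $s$ we have $|Tx(s)|\ge y_j(s)$ with probability at least $\frac14$. We truncate, integrate, and apply Lemma~\ref{compare}(i). For every $c>0$ this gives
\[
\rho(c2^jy_j)\le4\,\mathbb E\,\rho(c2^jTx)\le C\bigl(c\|T\|\,2^j\varphi(2^{-j})\bigr)^a .
\]
Since $q_X<1$, the numbers $2^j\varphi(2^{-j})$ decay geometrically. Summing over $j$, we obtain $\rho(cv_n(T))\le C(c\|T\|)^a$, with $C$ independent of $n$ and $c$. By monotone convergence, the set on which $\sup_nv_n(T)=\infty$ has measure at most $C(c\|T\|)^a$. Let $c\to0$.
\end{proof}

\begin{theorem}\label{diagonal}
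Let $X$ be an r.i.\ space with $q_X<1$. For each $T\in\LL(X)$, the sequence $(d_n(T))$ $uo$-converges in $L_0$ to a function $d(T)$ with
\[
\|d(T)\|_\infty\le4\kappa^2\|T\|.
\]
Consequently, $T\mapsto\int d(T)\,d\mu$ is a continuous linear functional on $\LL(X)$ which equals $1$ at the identity.
\end{theorem}

\begin{proof}
Let $E_n(s)$ be the member of $\pi_n$ containing $s$. For almost every $s$,
\[
d_n(T)(s)-d_{n+1}(T)(s)=\bigl(T\one_{E_n(s)\setminus E_{n+1}(s)}\bigr)(s).
\]
For $n<N$, the sets $E_n(s)\setminus E_{n+1}(s)$ are pairwise disjoint, and each is a union of members of $\pi_N$. Therefore
\[
\sum_{n<N}|d_n(T)-d_{n+1}(T)|\le v_N(T).
\]
By Lemma~\ref{variation}, $(d_n(T))$ converges a.e.\ to some $d(T)\in L_0$. The map $d$ is linear and $d(I)=\one$.

Suppose that $|d(T)|>t>0$ on a set of positive measure. This set fills more than half of some dyadic interval $E$. For large $n$, so does the set where $|d_n(T)|>t$. Put $x=\sum\varepsilon_F\one_F$, where $F$ runs over the members of $\pi_n$ contained in $E$. By \eqref{signs} and Fubini's theorem, some choice of signs gives $\mu(|Tx|>t)\ge\mu(E)/4$. Hence
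\[
t\,\varphi(\mu(E)/4)\le\|Tx\|\le\|T\|\varphi(\mu(E))\le4\kappa^2\|T\|\,\varphi(\mu(E)/4),
\]
and so $t\le4\kappa^2\|T\|$.
\end{proof}

\begin{remark}
For $X=L_p$ the diagonal can also be read off from Kalton's representation of operators \cite{K78}; see \cite{K84} for representations on other function spaces. The argument by truncation needs neither a representation nor order continuity of $X$.
\end{remark}

\section{A one-sided idempotent kernel}\label{s:kernel}

This section does not involve $X$. We construct an idempotent kernel indexed by affine maps of the line, each of which moves the origin strictly to the right.

\subsection{Splines}
Fix an integer $M\ge2$; constants in this section depend on $M$. Let $\Pi$ be the space of polynomials of degree less than $M$. Let $B$ be the convolution of $M$ copies of $\one_{[-1,0]}$, which is a cardinal B-spline. We recall its standard properties; see \cite[Chapter IX]{dB} and \cite[Chapter 4]{Ch}.

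\begin{itemize}
\item[(B1)] $B$ is positive on $(-M,0)$ and zero elsewhere. It agrees with a member of $\Pi$ between consecutive integers. It is of class $C^{M-2}$, and $B^{(M-2)}$ is Lipschitz.
\item[(B2)] $B=\sum_{i=0}^M\beta_i\,B\circ h_i$, where $h_i(x)=2x+i$ and $\beta_i=2^{1-M}\binom Mi$.
\item[(B3)] Each $q\in\Pi$ has a unique expansion $q=\sum_{j\in\ZZ}\lambda_j(q)B(\cdot-j)$. For $q=1$ all the coefficients equal $1$.
\end{itemize}

Put $\lambda=\lambda_0$. By uniqueness, $\lambda_j(q)=\lambda(q(\cdot+j))$. By Lagrange interpolation there are scalars $c_r$ such that
\[
\lambda(F)=\sum_{r=0}^{M-1}c_rF(r)
\]
for $F\in\Pi$. We use this formula to define $\lambda(F)$ for every $F\colon\RR\to\RR$. Note that $\sum c_r=1$. The point of this choice is that $\lambda$ only evaluates on $[0,\infty)$, where $B$ vanishes.

For $l\in\ZZ$ define
\[
\psi_l(F)=\lambda(F)-\sum_{\substack{0\le i\le M\\ i\equiv l\ (\mathrm{mod}\ 2)}}\beta_i\,\lambda(F\circ h_i).
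\]
This functional depends only on the parity of $l$. It is a linear combination of evaluations at integers in $[0,3M]$.

\begin{lemma}\label{moments}
Each $\psi_l$ vanishes on $\Pi$.
\end{lemma}

\begin{proof}
Let $q\in\Pi$. Expand $q(2\,\cdot)$ by (B3), evaluate at $x/2$, and apply (B2):
\[
q(x)=\sum_{j\in\ZZ}\sum_{i=0}^M\beta_i\,\lambda\bigl(q(2\cdot+2j)\bigr)B(x-2j+i).
\]
The coefficient of $B(x-l)$ is $\sum_{i\equiv l}\beta_i\lambda(q(2\cdot+i+l))$. By uniqueness it equals $\lambda(q(\cdot+l))$. Thus $\psi_l(q(\cdot+l))=0$, and $\Pi$ is translation invariant.
\end{proof}

\begin{example}
If $M=2$, then $B$ is the hat function with peak at $-1$ and $\lambda(F)=2F(0)-F(1)$. In this case
\begin{align*}
\psi_0(F)&=F(0)-F(1)-\tfrac12F(2)+\tfrac12F(4),\\
\psi_1(F)&=2F(0)-3F(1)+F(3).
\end{align*}
\end{example}

\subsection{Dyadic grids}
Let $D=\ZZ[\frac12]$, and let $G$ be the group, under composition, of the maps
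\[
g(x)=2^kx+b,\qquad k\in\ZZ,\ b\in D.
\]
We call $k=k(g)$ the \term{level} of $g$, so that $k(gh)=k(g)+k(h)$. The group $G$ acts on $\RR$, and we write $B_g=B\circ g^{-1}$. By the same formula it acts on the field of $2$-adic numbers.

Let $\ZZ_2$ be the ring of $2$-adic integers. For $\omega\in\ZZ_2$, let $\psi_\omega$ be $\psi_0$ or $\psi_1$ according to the parity of $\omega$, and put
\[
V_\omega=\{g\in G: g^{-1}\omega\in\ZZ_2\},\qquad V_\omega^k=\{g\in V_\omega:k(g)=k\}.
\]
The map $2^kx+b$ lies in $V_\omega$ exactly when $b\in D\cap(\omega+2^k\ZZ_2)$. This set is a coset of $2^k\ZZ$. It equals $2^k\ZZ$ if $k\le0$, and it is contained in $\ZZ$ if $k\ge0$. By (B3), $\sum_{g\in V_\omega^k}B_g=1$.

With $\omega$ fixed, define the locally finite sums
\[
A_kF=\sum_{g\in V_\omega^k}\lambda(F\circ g)\,B_g .
\]

\begin{lemma}\label{telescope}
For every $F\colon\RR\to\RR$ and $k\in\ZZ$,
\[
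A_kF-A_{k+1}F=\sum_{g\in V_\omega^k}\psi_{g^{-1}\omega}(F\circ g)\,B_g .
\]
If $F$ is continuous, then $A_kF\to F$ pointwise as $k\to-\infty$.
\end{lemma}

\begin{proof}
By (B2), $B_u=\sum_i\beta_iB_{uh_i^{-1}}$ for $u\in G$. Substitute this in $A_{k+1}F$ and write $u=gh_i$, so that $g$ has level $k$. We have $gh_i\in V_\omega$ if and only if $g^{-1}\omega\in i+2\ZZ_2$. This means that $g\in V_\omega$ and that $g^{-1}\omega$ has the parity of $i$. Therefore
\[
A_{k+1}F=\sum_{g\in V_\omega^k}\ \sum_{i\equiv g^{-1}\omega}\beta_i\,\lambda(F\circ g\circ h_i)\,B_g,
\]
which gives the formula.

The number $A_kF(x)$ is a convex combination of numbers $\sum_rc_rF(g(r))$ in which $|g(r)-x|\le2M2^k$. Since $\sum c_r=1$, the second assertion follows.
\end{proof}

\subsection{The kernel}
For $g\in G$ define a locally constant function on $\ZZ_2$ by
\[
K_g(\omega)=\begin{cases}\psi_\omega(B_g)&\text{if }g\in V_\omega,\\ 0&\text{otherwise.}\end{cases}
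\]
Let $S=\{g\in G:K_g\not\equiv0\}$, and let $S_k$ be the set of members of $S$ of level $k$.

\begin{lemma}\label{size}
The following hold, with $C$ independent of $k$.
\begin{enumerate}
\item $g(0)>0$ for every $g\in S$;
\item $S_k$ has at most $C$ elements;
\item $|K_g|\le C\min\{1,2^{-k(M-1)}\}$ for $g\in S_k$;
\item $S$ is not empty.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g(x)=2^kx+b$ belong to $S$. Then $B_g(r)\ne0$ for some integer $r\in[0,3M]$. By (B1),
\[
0\le r<b<r+2^kM.
\]
This proves (i). It also proves (ii) for $k\le0$, since then $b\in2^k\ZZ$.

Suppose $k>0$, so that $b\in\ZZ$. By Lemma~\ref{moments}, $B_g$ does not agree on $[0,3M]$ with a member of $\Pi$. Hence one of the knots $b-2^ki$, $0\le i\le M$, lies in $(0,3M)$. This leaves at most $3M(M+1)$ values of $b$, and (ii) follows.

Clearly $|K_g|\le C$. The function $B_g^{(M-2)}$ has Lipschitz constant at most $C2^{-k(M-1)}$. On $[0,3M]$, therefore, $B_g$ is within $C2^{-k(M-1)}$ of its Taylor polynomial of degree $M-2$ at $0$. Now (iii) follows from Lemma~\ref{moments}.

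For (iv), let $r$ be the largest index with $c_r\ne0$, and put $R=2r+M$. The largest point at which $\psi_M$ evaluates is $R$, with coefficient $-\beta_Mc_r\ne0$. Let $g(x)=x+R+M-1$. Then $g\in V_\omega$ for every $\omega$, we have $B_g(R)>0$, and $B_g$ vanishes at all smaller integers. Hence $K_g(\omega)\neq0$ when $\omega$ has the parity of $M$.
\end{proof}

\begin{proposition}\label{idempotent}
For all $\omega\in\ZZ_2$ and $u\in G$,
\[
\sum_{g\in V_\omega}K_g(\omega)\,K_{g^{-1}u}(g^{-1}\omega)=K_u(\omega),
\]
and the series converges absolutely.
\end{proposition}

\begin{proof}
By Lemma~\ref{size}, the absolute values of the terms of level $k$ add up to at most
\[
C\min\{1,2^{-k(M-1)}\}\min\{1,2^{(k-k(u))(M-1)}\}.
\]
This is summable over $k\in\ZZ$.

For $g\in V_\omega$, we have $g^{-1}u\in V_{g^{-1}\omega}$ if and only if $u\in V_\omega$. So both sides vanish when $u\notin V_\omega$. Suppose that $u\in V_\omega$ and put $F=B_u$. Then $B_{g^{-1}u}=F\circ g$. By Lemma~\ref{telescope}, the terms of level $k$ add up to
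\[
\sum_{g\in V_\omega^k}\psi_\omega(B_g)\,\psi_{g^{-1}\omega}(F\circ g)=\psi_\omega(A_kF)-\psi_\omega(A_{k+1}F).
\]
The series therefore telescopes. As $k\to-\infty$, we have $\psi_\omega(A_kF)\to\psi_\omega(F)=K_u(\omega)$. As $k\to+\infty$,
\[
\psi_\omega(A_kF)=\sum_{g\in S_k}\lambda(F\circ g)K_g(\omega)\longrightarrow0,
\]
by Lemma~\ref{size} and the boundedness of $F$.
\end{proof}

\section{The projection}\label{s:proj}

Let $X$ be an r.i.\ space. Choose $\gamma>0$, and then an integer $M\ge2$, such that
\begin{equation}\label{parameters}
\theta:=\max\{2\kappa\,2^{-\gamma},\ 2^{\gamma-(M-1)}\}<1/\kappa .
\end{equation}
In particular $0<\gamma<M-1$. We use the kernel of Section~\ref{s:kernel} for this $M$.

Let $D_+=D\cap[0,\infty)$ and
\[
\Omega=\ZZ_2\times[0,1]^{D_+}.
\]
Give $\Omega$ the product of the Haar probability measure and copies of $\mu$. Its points are written $(\omega,\xi)$, where $\xi=(\xi_t)_{t\in D_+}$. As $\Omega$ is an atomless standard probability space, it is isomorphic to $[0,1]$ modulo null sets. We may therefore regard $X$ as a space of functions on $\Omega$.

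By Lemma~\ref{size}(i), each $g\in S$ maps $D_+$ injectively into $D_+\setminus\{0\}$. So the map $\xi\mapsto\xi\circ g=(\xi_{g(t)})_{t\in D_+}$ preserves measure, and it discards the coordinate $\xi_0$. For $g\in S$ define
\[
(P_gf)(\omega,\xi)=2^{\gamma k(g)}K_g(\omega)\,f(g^{-1}\omega,\ \xi\circ g),
\]
where the right side is read as zero if $g\notin V_\omega$.

\begin{proposition}\label{projection}
For $f\in X$, the series $Pf=\sum_{g\in S}P_gf$ converges absolutely a.e. It defines a non-zero bounded projection $P$ on $X$. No function in the range of $P$ depends on the coordinate $\xi_0$.
\end{proposition}

\begin{proof}
We first prove boundedness. A map $g$ of level $k$ multiplies $2$-adic Haar measure by $2^{-k}$. Consider the function equal to $f(g^{-1}\omega,\xi\circ g)$ when $g\in V_\omega$, and to zero otherwise. Its distribution function is at most $2^{-k}m_f$. In particular, $P_g$ respects equality a.e.\ and convergence a.e. By \eqref{dilation} and Lemma~\ref{size}(iii),
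\[
\|P_g\|\le\begin{cases}C\,2^{\gamma k}(2\kappa)^{-k}&\text{if }k\le0,\\ C\,2^{\gamma k}2^{-k(M-1)}&\text{if }k\ge0.\end{cases}
\]
Thus $\|P_g\|\le C\theta^{|k|}$. Each level contains at most $C$ members of $S$, and $\kappa\theta<1$. By Lemma~\ref{compare}(ii), the function
\[
Rf=\sum_{g\in S}|P_gf|
\]
belongs to $X$, and $\|Rf\|\le C\|f\|$. Since $|Pf|\le Rf$, the operator $P$ is bounded. No $P_gf$ depends on $\xi_0$, so neither does $Pf$.

Next we show that $P^2=P$. For $g,h\in S$,
\[
(P_gP_hf)(\omega,\xi)=2^{\gamma k(gh)}K_g(\omega)K_h(g^{-1}\omega)\,f\bigl((gh)^{-1}\omega,\ \xi\circ(gh)\bigr),
\]
where the right side is read as zero unless both $g$ and $gh$ lie in $V_\omega$. Moreover, $\sum_{g,h}|P_gP_hf|=R(Rf)$ is finite a.e. We may therefore group the terms of $P^2f$ by the value of $u=gh$. Proposition~\ref{idempotent} then gives $P^2f=\sum_{u\in S}P_uf=Pf$.

It remains to see that $P\ne0$. Let $r=\one_{[0,1/2)}-\one_{[1/2,1]}$ and $f(\omega,\xi)=r(\xi_0)r(\xi_1)$. Then
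\[
Pf=\sum_{g\in S}2^{\gamma k(g)}K_g(\omega)\,r(\xi_{g(0)})\,r(\xi_{g(1)}).
\]
The series converges uniformly, because $0<\gamma<M-1$. The set $\{g(0),g(1)\}$ determines $g$, so the terms are pairwise orthogonal in $L_2(\Omega)$. Each term is non-zero in $L_2(\Omega)$, since $K_g$ is locally constant and not identically zero. As $S\neq\emptyset$, we conclude that $Pf\ne0$.
\end{proof}

From now on $Z$ denotes the range of $P$.

\begin{theorem}\label{trivial}
Suppose $q_X<1$. If $W$ is a complemented subspace of $Z$, then $\LL(W)$ has trivial dual.
\end{theorem}

\begin{proof}
The space $W$ is complemented in $X$; let $Q\colon X\to W$ be a projection. Fix $N$. For $1\le j\le N$, let $Q_j$ be multiplication by the indicator of the set $\{(j-1)/N\le\xi_0<j/N\}$. A function $z\in W$ does not depend on $\xi_0$, so $m_{Q_jz}=m_z/N$. Hence
\[
\|Q_jz\|\le H(1/N)\|z\|\qquad(z\in W).
\]
Every $T\in\LL(W)$ can be written as $T=\sum_{j=1}^NTQQ_j|_W$. If $\Phi$ is a continuous linear functional on $\LL(W)$, it follows that
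\[
|\Phi(T)|\le\|\Phi\|\,\|T\|\,\|Q\|\,N H(1/N).
\]
The right side tends to zero as $N\to\infty$, because $q_X<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{projection}, $Z$ is a non-zero complemented subspace of $X$. Since $\LL(Z)$ has trivial dual, $Z$ is infinite-dimensional. If a complemented subspace $W$ of $Z$ were isomorphic to $X$, then $\LL(W)$ would be isomorphic to $\LL(X)$. This contradicts Theorems~\ref{diagonal} and~\ref{trivial}.
\end{proof}

Recall from \cite{Ze} that a commutative unital complex quasi-Banach algebra has a continuous character. Recall also that the constants are not complemented in $L_p$ when $p<1$. The next result contrasts with both facts.

\begin{corollary}
Let $X=L_p$ with $0<p<1$.
\begin{enumerate}
\item $\LL(Z)$ is a non-zero unital $p$-Banach algebra with trivial dual.
\item There is a bounded projection of $L_p([0,1];Z)$ onto the subspace of constant functions.
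\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) is a case of Theorem~\ref{trivial}. For (ii), use $\xi_0$ as the variable in $[0,1]$. By Fubini's theorem this identifies $L_p([0,1];Z)$ isometrically with a subspace of $L_p(\Omega)$, and it identifies the constant functions with $Z$. Restrict $P$ to this subspace.
\end{proof}

\section{The complemented subspaces of $L_p$}\label{s:Lp}

In this section $0<p<1$ and $X=L_p$. We show that $Z$ is the only new space that occurs. Uniqueness of a possible counterexample belongs to Kalton's analysis of the problem (see \cite{K81,K03}), and we claim no novelty for it. We include a proof so that the classification can be checked from the following two results.

\begin{theorem}[Kalton \cite{K78}]\label{rep}
For each $T\in\LL(L_p)$ there are Borel functions $a_n\colon[0,1]\to\RR$ and Borel maps $\sigma_n\colon[0,1]\to[0,1]$ such that:
\begin{enumerate}
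\item $\sigma_m(s)\ne\sigma_n(s)$ whenever $m\ne n$;
\item $\sum_n\int_{\sigma_n^{-1}(E)}|a_n|^p\,d\mu\le\|T\|^p\mu(E)$ for every Borel set $E$;
\item $Tf=\sum_na_n\cdot(f\circ\sigma_n)$ a.e.\ for every $f\in L_p$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Rokhlin \cite{Ro}]\label{rokhlin}
Let $\nu$ be a finite Borel measure on $[0,1]$. Suppose the Borel map $\sigma\colon[0,1]\to[0,1]$ is not injective on any Borel set of positive $\nu$-measure. Then there is a Borel map $\eta\colon[0,1]\to[0,1]$ such that $(\sigma,\eta)$ is an isomorphism, modulo null sets, of $\nu$ onto $(\sigma_*\nu)\otimes\mu$.
\end{theorem}

We say that a space $W$ \term{factors through} an operator $T$ if $I_W=UTV$ for some bounded operators $U$ and $V$. Define $J\colon L_p\to L_p([0,1]^2)$ by $(Jf)(s,t)=f(s)$.

\begin{lemma}\label{factor}
Let $0\ne T\in\LL(L_p)$.
\begin{enumerate}
\item Either $L_p$ factors through $T$, or $T=UJ$ for some bounded operator $U$.
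\item Every closed subspace $W$ of $L_p$ that factors through $J$ also factors through $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent $T$ as in Theorem~\ref{rep}, and put $\nu_n=|a_n|^p\mu$. We first isolate a single term. Let $0<\varepsilon<1$, and suppose that $F\subseteq\{a_n\ne0\}$ is a Borel set with $\nu_n(F)>0$. Let $w$ be the density of $(\sigma_n)_*(\nu_n|_F)$. Let $N_{m,l}$ be the set of $s$ for which $\sigma_m(s)$ and $\sigma_n(s)$ lie in the same member of $\pi_l$, and let $w_l$ be the density of $\sum_{m\ne n}(\sigma_m)_*(\nu_m|_{N_{m,l}})$.

For $m\ne n$ the sets $N_{m,l}$ decrease to the empty set as $l\to\infty$. Thus $\int w_l\,d\mu\to0$ by dominated convergence. We can therefore find $l$ and a Borel set $E$ of positive measure, contained in one member of $\pi_l$, on which $w$ is bounded away from zero and $w_l\le\varepsilon^pw$. Put $F'=F\cap\sigma_n^{-1}(E)$. Extending functions on $E$ by zero, define
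\[
T_0,T_1\colon L_p(E,w\mu)\to L_p(F',\nu_n),\qquad T_0f=f\circ\sigma_n,\quad T_1f=a_n^{-1}(Tf)|_{F'} .
\]
Then $T_0$ is an isometry, and $T_1$ is obtained by composing $T$ with bounded operators. Also
\[
\|T_1f-T_0f\|^p\le\sum_{m\ne n}\int_{N_{m,l}}|f\circ\sigma_m|^p\,d\nu_m=\int_E|f|^pw_l\,d\mu,
\]
so $\|T_1-T_0\|\le\varepsilon$.

Suppose that some $\sigma_n$ is injective on such a set $F$. Then $T_0$ is a surjective isometry, and the Neumann series shows that $T_1$ is invertible. Hence $L_p$ factors through $T$. A space that factors through $J$ factors through the identity of $L_p$, so both (i) and (ii) hold.

Otherwise Theorem~\ref{rokhlin} applies to each pair $(\nu_n,\sigma_n)$ and gives a map $\eta_n$. For $f\in L_p([0,1]^2)$ put $Uf=\sum_na_nf(\sigma_n,\eta_n)$. Theorem~\ref{rep} shows that $\|U\|\le\|T\|$ and $UJ=T$. This proves (i).

To prove (ii) in this case, write $I_W=U_0JV_0$. Choose $n$ with $\nu_n\neq0$, let $F=\{a_n\ne0\}$, and take $\varepsilon$ with $\varepsilon\|U_0\|\|V_0\|<1$. By Theorem~\ref{rokhlin} applied to $\nu_n|_{F'}$, the operator $T_0$ equals $J$ up to surjective isometries. So $I_W=U_1T_0V_1$ with $\|U_1\|\|V_1\|=\|U_0\|\|V_0\|$. It follows that $U_1T_1V_1$ is invertible, and $W$ factors through $T$.
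\end{proof}

\begin{theorem}
Every non-zero complemented subspace of $L_p$ is isomorphic to exactly one of $L_p$ and $Z$. The space $Z$ is prime, and the algebra $\LL(Z)$ is simple.
\end{theorem}

\begin{proof}
We use Pe\l czy\'nski's decomposition method: if $Y\cong\ell_p(Y)$, and each of $Y$ and $W$ is isomorphic to a complemented subspace of the other, then $W\cong Y$.

By Theorem~\ref{main}, $L_p$ does not factor through $P$. Lemma~\ref{factor}(i) gives $P=UJ$, so $Z$ factors through $J$. Let $Y=\ell_p(Z)$, regarded as a complemented subspace of $\ell_p(L_p)\cong L_p$. The $\ell_p$-sum of countably many copies of $J$ equals $J$ up to surjective isometries. Hence $Y$ also factors through $J$.

Let $W$ be the range of a non-zero projection $T$ on $L_p$. If $L_p$ factors through $T$, the decomposition method gives $W\cong L_p$. If not, then $W$ factors through $J$ by Lemma~\ref{factor}(i). By Lemma~\ref{factor}(ii), $W$ factors through the projection onto $Y$, and $Y$ factors through $T$. The decomposition method now gives $W\cong Y$. This applies in particular to $W=Z$, so $Y\cong Z$.

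By Theorem~\ref{main}, no complemented subspace of $Z$ is isomorphic to $L_p$. So the two alternatives exclude each other, and $Z$ is prime. Finally, let $0\ne T\in\LL(Z)$. Lemma~\ref{factor}(ii), applied to $TP$, gives $I_Z=(U|_Z)\,T\,(PV)$ for some bounded $U$ and $V$. Thus $\LL(Z)$ is simple.
\end{proof}

\begin{question}
By Theorems~\ref{diagonal} and~\ref{trivial}, $Z$ is not isomorphic to any r.i.\ space with upper Boyd index less than one. Is $Z$ isomorphic to a quasi-Banach lattice?
\end{question}

\subsection*{Further remarks.}
The closest earlier work is Kalton's \cite{K78,K81}. The distinction in Lemma~\ref{factor} between locally injective and nowhere injective maps is his. So is the connection of the problem with projections onto the constants in vector-valued $L_p$-spaces; see also \cite{K03}. What is new here is the existence of the projection, that is, Propositions~\ref{idempotent} and~\ref{projection}.

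The topology of convergence in measure, an example of the unbounded topologies of \cite{Tay}, is used in Section~\ref{s:diag} to obtain the invariant that separates $X$ from $Z$. The kernel has several antecedents. The operators $A_k$ are spline quasi-interpolants, as in \cite{dBF}. Reproducing formulas with one-sided supports were used by Rychkov \cite{Ry} to construct extension operators. On Hilbert space, non-zero idempotents that are strictly triangular with respect to a nest appear in the work of Larson \cite{La}, and this suggested looking for a one-sided kernel.

\begin{thebibliography}{99}

\bibitem{dB} C.~de Boor, \emph{A practical guide to splines}, revised ed., Springer, New York, 2001.

\bibitem{dBF} C.~de Boor and G.~J. Fix, Spline approximation by quasiinterpolants, \emph{J. Approx. Theory} 8 (1973), 19--45.

\bibitem{Ch} C.~K. Chui, \emph{An introduction to wavelets}, Academic Press, Boston, 1992.

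\bibitem{K78} N.~J. Kalton, The endomorphisms of $L_p$ $(0\le p\le1)$, \emph{Indiana Univ. Math. J.} 27 (1978), 353--381.

\bibitem{K81} N.~J. Kalton, Isomorphisms between $L_p$-function spaces when $p<1$, \emph{J. Funct. Anal.} 42 (1981), 299--337.

\bibitem{K84} N.~J. Kalton, Representations of operators between function spaces, \emph{Indiana Univ. Math. J.} 33 (1984), 639--665.

\bibitem{K03} N.~J. Kalton, Quasi-Banach spaces, in \emph{Handbook of the geometry of Banach spaces}, Vol.~2, North-Holland, Amsterdam, 2003, 1099--1130.

\bibitem{KPR} N.~J. Kalton, N.~T. Peck and J.~W. Roberts, \emph{An $F$-space sampler}, London Math. Soc. Lecture Note Ser. 89, Cambridge Univ. Press, 1984.

\bibitem{La} D.~R. Larson, Nest algebras and similarity transformations, \emph{Ann. of Math.} 121 (1985), 409--427.

\bibitem{Ro} V.~A. Rokhlin, On the fundamental ideas of measure theory, \emph{Mat. Sbornik} 25 (1949), 107--150.

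\bibitem{Ry} V.~S. Rychkov, On restrictions and extensions of the Besov and Triebel--Lizorkin spaces with respect to Lipschitz domains, \emph{J. London Math. Soc.} 60 (1999), 237--257.

\bibitem{St} W.~J. Stiles, Some properties of $\ell_p$, $0<p<1$, \emph{Studia Math.} 42 (1972), 109--119.

\bibitem{Tay} M.~A. Taylor, Unbounded topologies and $uo$-convergence in locally solid vector lattices, \emph{J. Math. Anal. Appl.} 472 (2019), 981--1000.

\bibitem{Ze} W.~\.Zelazko, On the locally bounded and $m$-convex topological algebras, \emph{Studia Math.} 19 (1960), 333--356.

\end{thebibliography}

\end{document}
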